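\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem*{note}{Note}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proofclaim}{\par\noindent{\it Proof of claim}:}{\hfill$\blacksquare$\par\medskip}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PC}{\ensuremath{\mathsf{PC}_{\Q}}}
\newcommand{\PCS}{\ensuremath{\mathsf{PC}^{\surd}_{\Q}}}
\newcommand{\EPC}{\ensuremath{\mathsf{Ext}\text{-}\mathsf{PC}_{\Q}}}
\newcommand{\EPCS}{\ensuremath{\mathsf{Ext}\text{-}\mathsf{PC}^{\surd}_{\Q}}}
\newcommand{\RL}{\ensuremath{\mathsf{Res}\text{-}\mathsf{Lin}}}
\newcommand{\BVP}{\ensuremath{\mathsf{BVP}_n}}
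\newcommand{\Size}{\mathit{Size}}
\newcommand{\cE}{\mathcal{E}}

\title{Lower Bounds for All Subset-Sum Instances\\ in Polynomial Calculus with Extension Rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Polynomial Calculus over $\Q$ with extension variables and the square root rule. Alekseev showed that one subset-sum instance, the binary value principle, needs refutations of exponential bit size in this system. We determine the refutation size of \emph{every} subset-sum instance up to a polynomial. If an integer affine form $L$ takes $N$ values on the Boolean cube, none of them zero, then every refutation of $L=0$ has size $\Omega(N^{1/4})$, while size $N$ times a polynomial in the length of $L$ is enough. The main ingredient is a theorem about integers: if $|A|=|B|=k$ and $0\notin A+B$, then at least $\sqrt{k/8}-1$ primes divide elements of $A+B$.

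We also show that the square root rule can be removed from refutations at polynomial cost. Hence Polynomial Calculus with extension variables p-simulates $\RL$ refutations, which answers a question of Alekseev.
\end{abstract}

\section{Introduction}
The program of Cook and Reckhow \cite{CR79} asks for lower bounds in stronger and stronger proof systems. For formulas in CNF, systems with an unrestricted extension rule are far out of reach. Algebraic systems can also refute equations that do not come from Boolean formulas, and for such equations the extension rule is better understood. The basic example is subset sum: a single linear equation in Boolean variables. In this work we find out which subset-sum instances are hard.

\paragraph{Algebraic proof systems.}
Polynomial Calculus was introduced in \cite{CEI96}. Grigoriev and Hirsch \cite{GH03} added the square root rule, and Impagliazzo, Mouli and Pitassi \cite{IMP20} showed that extension variables of constant depth already make the system very strong. Alekseev \cite{Ale20,Ale26} allowed both square roots and extension variables of any depth. He proved that the resulting system $\EPCS$ needs bit size $2^{\Omega(n)}$ to refute the binary value principle $\BVP$,
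$$1+x_1+2x_2+\dots+2^{n-1}x_n=0 .$$
His proof develops the divisibility argument that Alekseev, Grigoriev, Hirsch and Tzameret \cite{AGHT} used for a conditional lower bound in the Ideal Proof System. It rests on a special feature of $\BVP$: every prime below $2^n$ is a value of the left-hand side. Alekseev and Hirsch \cite{AH} studied this principle with other positive free terms, and proved a lower bound for deriving unsatisfiable CNFs from it. As far as we know, no lower bound for general subset-sum instances was available in this system. In the other direction, Forbes, Shpilka, Tzameret and Wigderson \cite{FSTW} gave Ideal Proof System refutations of size polynomial in the number of subset sums.

\paragraph{Logic-style systems.}
The system $\RL$ of Raz and Tzameret \cite{RT08} works with disjunctions of linear equations. Over $\Q$, Part and Tzameret \cite{PT21} proved an exponential dag-like lower bound for $\BVP$, and a tree-like lower bound for all subset-sum instances. Alekseev \cite{Ale20} simulated $\RL$ in $\EPCS$ and asked whether square roots are needed to simulate its refutations. Over fixed prime fields, Braun \cite{Bra26} and Pang \cite{Pang26} have recently obtained dag-like lower bounds for CNFs. Those results concern different systems and are incomparable with ours.

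\subsection{Our results}
Let $L=a_0+a_1x_1+\dots+a_nx_n$ have nonzero integer coefficients and no root in $\{0,1\}^n$. Let $N$ be the number of values that $L$ takes on $\{0,1\}^n$, and let $W=|a_0|+\dots+|a_n|$.

\begin{theorem}\label{thm:main}
For every such $L$, every $\EPCS$ refutation of $L=0$ with the Boolean axioms has size
$$\Omega\left(\max\left\{N^{1/4},\ \frac{N^{1/2}}{\log W}\right\}\cdot\log N\right).$$
There is a refutation of size $O(nN\log W)$ that does not use square roots. All implied constants are absolute.
\end{theorem}

Thus the size of the shortest refutation is polynomially related to $N+\Size(L)$. Up to a polynomial, extension variables give nothing beyond dynamic programming on any instance. For example, every instance with distinct subset sums needs size $\Omega(2^{n/4})$, and size $2^{n/2}/\mathrm{poly}(n)$ if the weights have $\mathrm{poly}(n)$ bits.

The main theorem of \cite{Ale20} is the case $L=1+\sum_i 2^{i-1}x_i$. We derive Theorem~\ref{thm:main} from a more general bound (Theorem~\ref{thm:general}), which gives back the full $\Omega(2^n)$ for $\BVP$ and also applies when the weights are given by circuits. As in \cite{Ale20}, the bounds are on bit size, and they say nothing about formulas in CNF.

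From \cite{Ale20} we take the observation that a refutation has to mention every prime dividing a value of $L$. For a general $L$ the difficulty is to show that there are many such primes. The set of values is a sum of two sets of size about $\sqrt N$, so it is enough to prove the following.

\begin{theorem}\label{thm:intro-primes}
If $A$ and $B$ are sets of $k$ integers and $0\notin A+B$, then $\prod_{a\in A,\,b\in B}(a+b)$ has at least $\sqrt{k/8}-1$ distinct prime factors.
\end{theorem}

This question goes back to Erd\H{o}s and Tur\'an \cite{ET34}, who proved a logarithmic bound for $A=B$. Gy\H{o}ry, Stewart and Tijdeman \cite{GST86} proved the bound $\Omega(\log k)$ for two sets of positive integers. We know of no better general bound for two sets, and a logarithmic bound is too weak to say anything about refutations. The results on prime factors of subset sums in \cite{ESS94,CMY26} give bounds polynomial in the number of weights, whereas we need a bound polynomial in $N$.

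The closest work concerns the case of one set, known as Erd\H{o}s problem 126. As we recall it, an AI-generated proof reported by the project \cite{AB26} gave a bound of order $\sqrt k$ for that case. We quote this from memory. To our recollection that proof views residue classes modulo prime powers as nested families and compares the resulting quadratic forms with a logarithmic kernel, and we claim no credit for this idea. Counting congruent pairs against the size of differences is also the principle of Gallagher's larger sieve \cite{Gal71}, and weighted arcs of a cyclic order are familiar from the theory of finite metrics \cite{BD92}. Our proof for two unrelated sets is self-contained.

Finally, we answer the first open problem of \cite{Ale20}.

\begin{theorem}\label{thm:intro-sqrt}
$\EPC$ p-simulates $\EPCS$ refutations. Consequently, it p-simulates $\RL$ refutations with coefficients written in binary.
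\end{theorem}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} defines the proof systems and the size measure. In Section~\ref{sec:lower} we first count the prime factors of a sumset (Theorem~\ref{thm:primes}) and then turn this count into a lower bound for refutations (Theorems~\ref{thm:general} and~\ref{thm:lower}). Section~\ref{sec:upper} contains the upper bound. In Section~\ref{sec:connection} we remove the square root rule and draw the consequences for $\RL$.

\section{Preliminaries}\label{sec:prelim}
We write $\log$ for the binary logarithm and $\ln$ for the natural one.

\begin{definition}[Size of a polynomial]
A nonzero rational $p/q$ in lowest terms, with $q>0$, has size $1+\lceil\log|p|\rceil+\lceil\log q\rceil$. The size of a term is the size of its coefficient plus its degree. The size $\Size(F)$ of a polynomial $F$ is the sum of the sizes of its terms. We put $\Size(0)=1$.
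\end{definition}

\begin{definition}[Polynomial Calculus with square root]
Let $\Gamma$ be a finite set of polynomials over $\Q$. A $\PCS$ refutation of $\Gamma$ is a sequence of polynomials $R_1,\dots,R_t$, called lines, in which $R_t$ is a nonzero constant and each $R_l$ belongs to $\Gamma$ or satisfies one of the following for some $i,j<l$:
\begin{itemize}
\item $R_l=\alpha R_i+\beta R_j$ with scalars $\alpha,\beta\in\Q$;
\item $R_l=\xi R_j$ for a variable $\xi$;
\item $R_l^2=R_j$ (the square root rule).
\end{itemize}
Its size is the total size of its lines and scalars. Without the last rule we get $\PC$.
\end{definition}

\begin{definition}[Extension rule]
An $\EPCS$ refutation of $\Gamma\subset\Q[\vec x]$ is a $\PCS$ refutation of
$$\Gamma'=\Gamma\cup\{y_1-Q_1,\ \dots,\ y_m-Q_m\},$$
where $m$ is arbitrary, the $y_j$ are new variables, and $Q_j\in\Q[\vec x,y_1,\dots,y_{j-1}]$. The system $\EPC$ is obtained from $\PC$ in the same way.
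\end{definition}

\begin{note}
The definition of size in \cite{Ale20} counts only the bits of the coefficients of the lines, although the lower bound proof there also charges for the scalars. Our lower bound never uses the cost of monomials. In the Appendix we show that a bound $N^{\Omega(1)}$ holds under that definition too, with the scalars free of charge.
\end{note}

All our constructions of derivations use the following simple fact.

\begin{lemma}\label{lem:comb}
Once $F_1,\dots,F_r$ are derived, any polynomial $\sum_i G_iF_i$ can be derived without square roots, in additional size polynomial in $\sum_i(\Size(F_i)+\Size(G_i))$. The additional size is $O(b)$ if $r$, the degrees and the numbers of terms are bounded by a constant and all coefficients have size at most $b$.
\end{lemma}

\begin{proof}
Multiply $F_i$ by each monomial of $G_i$, one variable at a time. Then add up the results one by one, with the coefficients of $G_i$ as scalars.
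\end{proof}

\section{Lower bound}\label{sec:lower}

\begin{definition}[Subset-sum instance]
Let $n\ge1$, and let $L=a_0+a_1x_1+\dots+a_nx_n$ have nonzero integer coefficients and no root in $\{0,1\}^n$. The \textbf{subset-sum instance} $\Gamma_L$ is the set $\{L,\ x_1^2-x_1,\dots,x_n^2-x_n\}$. For $0\le j\le n$ we put
$$H_j=\{a_0+a_1u_1+\dots+a_ju_j : u_1,\dots,u_j\in\{0,1\}\}.$$
Thus $H_0\subset H_1\subset\dots\subset H_n$. We write $N=|H_n|$ and $W=\sum_{i=0}^n|a_i|$.
\end{definition}

We begin with the statement about integers. It contains Theorem~\ref{thm:intro-primes}, which is trivial for $k=1$.

\begin{theorem}\label{thm:primes}
Let $A$ and $B$ be sets of $k\ge2$ integers such that $1\le|a+b|\le W$ for all $a\in A$ and $b\in B$. Let $s$ be the number of primes that divide at least one of the sums $a+b$. Then
$$k\le 8(s+1)^2\qquad\text{and}\qquad k\le 30(s+1)\log(2W).$$
\end{theorem}

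\begin{proof}
Put $C=-B$ and $X=A\cup C$. No sum vanishes, so $A$ and $C$ are disjoint and $|X|=2k$. The diameter $\delta=\max X-\min X$ is at most $2W$. Let $V$ consist of our $s$ primes and the symbol $\infty$. For distinct $x,y\in X$ define
$$d_\infty(x,y)=-\ln|x-y|,\qquad d_p(x,y)=\nu_p(x-y)\ln p,\qquad \tau(x,y)=-\sum_{v\in V}d_v(x,y),$$
where $\nu_p(z)$ is the exponent of $p$ in $z$. Then $\tau(x,y)$ is the logarithm of the integer that remains of $|x-y|$ when the primes of $V$ are divided out. Therefore
\begin{equation}\label{eq:tau}
\tau(x,y)\ge0\ \text{ for all } x\ne y,\qquad \tau(a,c)=0\ \text{ for all } a\in A,\ c\in C .
\end{equation}

We first write every $d_v$, up to terms that depend on one point only, as a weighted count of arcs. An \emph{arc} of a cyclic order is a set of consecutive elements.

\begin{claim}\label{cl:arcs}
For every $v\in V$ there are a cyclic order on $X$, weights $w_v(J)\ge0$ on its arcs $J$ with $2\le|J|\le k$, and a function $r_v\colon X\to\mathbb R$, with the following properties. For all $x,y\in X$ put $K_v(x,y)=\sum_{J\ni x,y}w_v(J)$. Then
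\begin{equation}\label{eq:K}
K_v(x,y)=d_v(x,y)+r_v(x)+r_v(y)\qquad\text{for } x\ne y,
\end{equation}
and
\begin{equation}\label{eq:cross}
\sum_{v\in V}\ \sum_{a\in A,\,c\in C}K_v(a,c)\le k^2\ln\delta .
\end{equation}
\end{claim}

\begin{proofclaim}
We start by finding a linear order on $X$, a constant $\gamma_v$, and weights $\omega_v(I)\ge0$ on the intervals $I\neq X$ with $|I|\ge2$, such that
\begin{equation}\label{eq:intervals}
d_v(x,y)=\gamma_v+\sum_{I\ni x,y}\omega_v(I)\qquad\text{for } x\ne y .
\end{equation}

\textbf{Case 1:} $v=p$ is a prime. Order $X$ lexicographically by the sequences $(x\bmod p,\ x\bmod p^2,\dots)$. Then the classes into which congruence modulo $p^j$ divides $X$ are intervals. For $|I|\ge2$ let $\omega_p(I)$ be $\ln p$ times the number of $j\ge1$ for which $I$ is such a class. This number is finite. Let $\gamma_p\ge0$ be the same quantity for $I=X$. Since $\nu_p(x-y)$ is the number of $j\ge1$ with $x\equiv y\pmod{p^j}$, we get \eqref{eq:intervals}.

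\textbf{Case 2:} $v=\infty$. Use the usual order $e_1<\dots<e_{2k}$ of $X$, and put $\gamma_\infty=-\ln\delta$. Let $f(i,j)=\ln\frac{\delta}{e_j-e_i}$ for $1\le i<j\le 2k$, and let $f(i,j)=0$ if $i=0$ or $j=2k+1$. Give the interval $\{e_i,\dots,e_j\}$ the weight
$$f(i,j)-f(i-1,j)-f(i,j+1)+f(i-1,j+1).$$
By telescoping, the intervals that contain $e_i$ and $e_j$ have total weight $f(i,j)$. The interval $X$ has weight $f(1,2k)=0$. This gives \eqref{eq:intervals}.

It remains to check the signs. If exactly one of $i=1$ and $j=2k$ holds, the weight is the logarithm of a ratio of a longer distance to a shorter one, so it is positive. If neither holds, let $\lambda_1,\lambda_2,\lambda_3$ be the successive gaps between $e_{i-1},e_i,e_j,e_{j+1}$. The weight is $\ln\frac{(\lambda_1+\lambda_2)(\lambda_2+\lambda_3)}{\lambda_2(\lambda_1+\lambda_2+\lambda_3)}$, which is positive because
\begin{equation}\label{eq:ptolemy}
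(\lambda_1+\lambda_2)(\lambda_2+\lambda_3)=\lambda_2(\lambda_1+\lambda_2+\lambda_3)+\lambda_1\lambda_3 .
\end{equation}

In both cases, now close the linear order into a cycle. Move the weight of every interval $I$ with $|I|>k$ to the arc $J=X\setminus I$, adding it to any weight that $J$ already has. Since
$$1_I(x)1_I(y)=1_J(x)1_J(y)+\left(\tfrac12-1_J(x)\right)+\left(\tfrac12-1_J(y)\right),$$
this changes the sum in \eqref{eq:intervals} only by an expression of the form $r(x)+r(y)$. The constant $\gamma_v$ has this form as well. Arcs with one element contain no pair $x\ne y$, and we discard them. This defines $w_v$ and proves \eqref{eq:K}.

Finally, if $|I|>k$ and $J=X\setminus I$, then
$$|I\cap A|\,|I\cap C|-|J\cap A|\,|J\cap C|=k(|I|-k)>0 .$$
Hence $\sum_{a,c}K_v(a,c)\le\sum_{a,c}(d_v(a,c)-\gamma_v)$. Sum this over $v$. We have $\sum_v d_v(a,c)=0$ by \eqref{eq:tau}, and $-\sum_v\gamma_v\le\ln\delta$. This proves \eqref{eq:cross}.
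\end{proofclaim}

Put $h(x)=\sum_{v\in V}r_v(x)$. Summing \eqref{eq:K} over $v$ gives
\begin{equation}\label{eq:sum}
\sum_{v\in V}K_v(x,y)=h(x)+h(y)-\tau(x,y)\qquad\text{for } x\ne y .
\end{equation}
We will compare the quantities
$$\eta=\sum_{x\in X}h(x),\qquad \Delta=\sum_{v\in V}\sum_{x\in X}K_v(x,x),\qquad \cE_v=\sum_J w_v(J)|J|^2 .$$
Sum \eqref{eq:sum} over $A\times C$, where $\tau$ vanishes:
$$k\eta=\sum_{v}\sum_{a,c}K_v(a,c)=\sum_v\sum_J w_v(J)\,|J\cap A|\,|J\cap C| .$$
Using $|J\cap A|\,|J\cap C|\le|J|^2/4$ and \eqref{eq:cross}, we obtain
\begin{equation}\label{eq:eta}
0\le k\eta\le\frac14\sum_{v\in V}\cE_v,\qquad\qquad \eta\le k\ln\delta .
\end{equation}

\begin{claim}\label{cl:trace}
$\Delta\le4(s+1)\eta$.
\end{claim}

\begin{proofclaim}
Fix $v$, and let $x^+$ be the successor of $x$ in the cyclic order of $v$. An arc $J$ with $2\le|J|\le k$ contains both $x$ and $x^+$ for exactly $|J|-1\ge|J|/2$ elements $x$. All the functions $K_u$ and $\tau$ are nonnegative, so \eqref{eq:sum} gives $K_v(x,x^+)\le h(x)+h(x^+)$. Therefore
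$$\sum_x K_v(x,x)=\sum_J w_v(J)|J|\le2\sum_x K_v(x,x^+)\le2\sum_x\left(h(x)+h(x^+)\right)=4\eta .$$
Now sum over the $s+1$ elements of $V$.
\end{proofclaim}

\begin{claim}\label{cl:energy}
$\cE_v\le30(s+1)\eta$ for every $v\in V$.
\end{claim}

\begin{proofclaim}
Call $\mu\colon X\to\mathbb R$ \emph{admissible} if $\mu\ge0$ on $A$, $\mu\le0$ on $C$, and $\sum_x\mu(x)=0$. Write $\mu(J)=\sum_{x\in J}\mu(x)$. Expanding the squares and using \eqref{eq:sum}, we get
$$\sum_{u\in V}\sum_J w_u(J)\mu(J)^2=\sum_x\mu(x)^2\sum_{u\in V}K_u(x,x)+\sum_{x\ne y}\mu(x)\mu(y)\left(h(x)+h(y)-\tau(x,y)\right),$$
where the last sum is over ordered pairs. Let $\mu$ be admissible. Since $\mu$ sums to zero,
$$\sum_{x\ne y}\mu(x)\mu(y)(h(x)+h(y))=-2\sum_x\mu(x)^2h(x).$$
Also $\mu(x)\mu(y)\tau(x,y)\ge0$ for all $x\neq y$. Indeed, $\mu(x)\mu(y)$ can be negative only when one point is in $A$ and the other is in $C$, and then $\tau(x,y)=0$. Keeping only $u=v$ on the left, we conclude that
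\begin{equation}\label{eq:test}
\sum_J w_v(J)\mu(J)^2\le\sum_x\mu(x)^2\Bigl(\sum_{u\in V}K_u(x,x)-2h(x)\Bigr).
\end{equation}

Number the elements of $X$ by $0,\dots,2k-1$ along the cyclic order of $v$, and put $\theta(x)=\pi j/k$ if $x$ has number $j$. Let $\sigma=1_A-1_C$. The four functions $\sigma\pm\cos\theta$ and $\sigma\pm\sin\theta$ are admissible. At every point $x$ their squares add up to $6$. For an arc $J$ with $|J|\le k$, the four numbers $\mu(J)^2$ add up to
$$4\sigma(J)^2+2\Bigl|\sum_{x\in J}e^{\mathrm i\theta(x)}\Bigr|^2\ \ge\ 2\left(\frac{\sin(\pi|J|/2k)}{\sin(\pi/2k)}\right)^2\ \ge\ \frac{8}{\pi^2}|J|^2 .$$
Here we used $2z/\pi\le\sin z\le z$ for $0\le z\le\pi/2$. Add the four instances of \eqref{eq:test} and apply $\eta\ge0$ and Claim~\ref{cl:trace}:
$$\frac8{\pi^2}\,\cE_v\le6(\Delta-2\eta)\le24(s+1)\eta .$$
The claim follows because $3\pi^2<30$.
\end{proofclaim}

\begin{claim}\label{cl:real}
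$\cE_\infty\ge k^2\ln2$.
\end{claim}

\begin{proofclaim}
Take any four points $z_1<z_2<z_3<z_4$ of $X$, and write $K_{ij}=K_\infty(z_i,z_j)$. Put
$$\rho=(z_3-z_1)(z_4-z_2),\qquad\rho_1=(z_2-z_1)(z_4-z_3),\qquad\rho_2=(z_3-z_2)(z_4-z_1).$$
By \eqref{eq:ptolemy} we have $\rho=\rho_1+\rho_2$, and so $\rho^2\ge4\rho_1\rho_2$. By \eqref{eq:K}, in which the terms $r_\infty$ cancel,
$$K_{12}+K_{34}+K_{23}+K_{14}-2K_{13}-2K_{24}=\ln\frac{\rho^2}{\rho_1\rho_2}\ge\ln4 .$$
Since $K_\infty\ge0$, the six numbers $K_{ij}$ with $i<j$ add up to at least $\ln4$. Averaging over all quadruples, we see that the mean of $K_\infty$ over pairs of distinct points is at least $(\ln2)/3$. As $k\ge2$,
$$\cE_\infty=\sum_{x,y\in X}K_\infty(x,y)\ge2k(2k-1)\frac{\ln2}3\ge k^2\ln2 .$$
\end{proofclaim}

Claims~\ref{cl:energy} and~\ref{cl:real} give $k^2\ln2\le30(s+1)\eta$. In particular $\eta>0$. Together with $\eta\le k\ln\delta\le k\ln(2W)$, this proves $k\le30(s+1)\log(2W)$. By \eqref{eq:eta} and Claim~\ref{cl:energy} we also have $k\eta\le\frac{30}4(s+1)^2\eta$. Dividing by $\eta$ proves $k\le8(s+1)^2$.
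\end{proof}

We now pass to refutations. The next lemma is the divisibility argument of \cite{Ale20}. We carry it out directly over $\Q$, without converting the refutation into an integer one.

\begin{lemma}\label{lem:div}
Let $\Pi$ be an $\EPCS$ refutation of $\Gamma\subset\Z[x_1,\dots,x_n]$ with last line $M$. Let $D$ be the absolute value of the numerator of $M$, multiplied by the denominators of all coefficients of the lines and of all scalars. If a prime $p$ and a point $\vec u\in\Z^n$ satisfy $p\mid P(\vec u)$ for all $P\in\Gamma$, then $p\mid D$. Moreover, $\log D\le\Size(\Pi)$.
\end{lemma}

\begin{proof}
The last statement is immediate from the definition of size. Suppose that $p\nmid D$. Then all coefficients and scalars lie in the ring $\Z_{(p)}$ of fractions whose denominator is not divisible by $p$. If an extension axiom $y_j-Q_j$ is not a line of $\Pi$, we may replace $Q_j$ by $0$. So we can assume that every $Q_j$ has coefficients in $\Z_{(p)}$. Define $c_j=Q_j(\vec u,c_1,\dots,c_{j-1})\in\Z_{(p)}$ for $j=1,\dots,m$.

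We show by induction that $R_l(\vec u,\vec c)$ lies in the prime ideal $p\Z_{(p)}$ for every line $R_l$. This holds for the members of $\Gamma$ by assumption, and the extension axioms evaluate to $0$. It is preserved by linear combinations and by multiplications, since the scalars and the values of the variables are in $\Z_{(p)}$. If $R_l^2=R_j$, then $R_l(\vec u,\vec c)$ is an element of $\Z_{(p)}$ whose square lies in the ideal, so it lies in the ideal too. Thus $M\in p\Z_{(p)}$, which contradicts $p\nmid D$.
\end{proof}

\begin{theorem}\label{thm:general}
Let $\Gamma=\{F,P_1,\dots,P_r\}\subset\Z[x_1,\dots,x_n]$, and let $A$, $B$, $k$ and $W$ be as in Theorem~\ref{thm:primes}. Suppose that every element of $A+B$ is the value of $F$ at some common integer zero of $P_1,\dots,P_r$. Then every $\EPCS$ refutation of $\Gamma$ has size
$$\Omega\left(\max\left\{\sqrt k,\ \frac{k}{\log W}\right\}\cdot\log k\right).$$
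\end{theorem}

\begin{proof}
Note that $W\ge2$, since $A+B$ has at least three elements. If a prime $p$ divides $a+b$, then at the corresponding point it divides the values of all members of $\Gamma$. By Lemma~\ref{lem:div}, all $s$ such primes divide $D$. The $i$-th prime is at least $i+1$, so the size is at least $\log((s+1)!)\ge(s+1)\log\frac{s+1}{e}$. By Theorem~\ref{thm:primes},
$$s+1\ge\max\left\{\sqrt{k/8},\ \frac{k}{30\log(2W)}\right\}.$$
This proves the bound for all $k$ above an absolute constant. For smaller $k$ it holds because the size is at least $1$.
\end{proof}

\begin{note}
For $\BVP$ we may take $A=\{1,\dots,2^{n-1}\}$, $B=\{0,\dots,2^{n-1}-1\}$ and $W=2^n$, and we get the bound $\Omega(2^n)$. The bound $\Omega(\sqrt k\log k)$ does not involve $W$. So it remains useful when the weights are doubly exponential numbers computed by circuits, with the gate equations among the $P_i$.
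\end{note}

\begin{theorem}\label{thm:lower}
Every $\EPCS$ refutation of a subset-sum instance $\Gamma_L$ has size
$$\Omega\left(\max\{N^{1/4},\ N^{1/2}/\log W\}\cdot\log N\right).$$
\end{theorem}

\begin{proof}
We may assume that $N\ge3$. Let $j$ be the least index with $|H_j|\ge\sqrt{N/2}$. Since $|H_0|=1$, we have $j\ge1$ and $|H_j|\le2|H_{j-1}|<\sqrt{2N}$. Let $T$ be the set of subset sums of $a_{j+1},\dots,a_n$, including $0$. Then $H_n=H_j+T$, so $|T|\ge N/|H_j|\ge\sqrt{N/2}$.

Choose $A\subseteq H_j$ and $B\subseteq T$ of size $k=\lceil\sqrt{N/2}\,\rceil\ge2$. Every element of $A+B$ is a value of $L$ at a Boolean point, so it is nonzero and at most $W$ in absolute value. Apply Theorem~\ref{thm:general} with $F=L$ and $P_i=x_i^2-x_i$.
\end{proof}

\section{Upper bound}\label{sec:upper}
The following refutation is the usual dynamic programming algorithm; compare the refutations in \cite{FSTW,PT21}. We give the details to control the bit size. Together with Theorem~\ref{thm:lower}, it proves Theorem~\ref{thm:main}.

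\begin{theorem}\label{thm:upper}
Every subset-sum instance $\Gamma_L$ has an $\EPC$ refutation of size
$$O\Bigl(\Bigl(n^2+\sum_{j=0}^n|H_j|\Bigr)\log W\Bigr)=O(nN\log W).$$
\end{theorem}

\begin{proof}
For $j=n,\dots,0$ introduce extension variables $z_j$ and $g_{j,c}$, where $c\in H_j$, by
$$z_n=0,\quad z_{j-1}=z_j+a_jx_j,\qquad g_{n,c}=1/c,\quad g_{j-1,c}=(1-x_j)g_{j,c}+x_jg_{j,c+a_j}.$$
This is possible because $0\notin H_n$. We derive the polynomials $E_{j,c}=g_{j,c}(c+z_j)-1$ for all $c\in H_j$, by downward induction on $j$.

\textit{Base case:} $E_{n,c}=c\,(g_{n,c}-1/c)+g_{n,c}z_n$ is a combination of two extension axioms.

\textit{Induction step:} let $c\in H_{j-1}$. Write $x=x_j$, $a=a_j$, $g=g_{j,c}$, $g'=g_{j,c+a}$ and $G=g_{j-1,c}$. Then
\begin{multline*}
E_{j-1,c}=(1-x)E_{j,c}+xE_{j,c+a}+a(g'-g)(x^2-x)\\
+(c+z_j+ax)\bigl(G-(1-x)g-xg'\bigr)+G\,(z_{j-1}-z_j-ax).
\end{multline*}
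The right-hand side is a combination of two earlier lines, a Boolean axiom and two extension axioms. By Lemma~\ref{lem:comb}, each $E_{j,c}$ costs $O(\log W)$.

Next we derive $a_0+z_0=L+z_n+\sum_{j=1}^n(z_{j-1}-z_j-a_jx_j)$, at cost $O(n^2\log W)$. The last line is $1=g_{0,a_0}(a_0+z_0)-E_{0,a_0}$. The weights are nonzero, so the inclusions $H_{j-1}\subset H_j$ are strict and $N\ge n+1$. This gives the second form of the bound.
\end{proof}

For $\BVP$ the size is $O(n2^n)$, so the bound $\Omega(2^n)$ is optimal up to a factor of $n$.

\begin{corollary}
Let $\ell=N+\Size(L)$. In both $\EPCS$ and $\EPC$, the shortest refutation of $\Gamma_L$ has size $\Omega(\ell^{1/4})$ and $O(\ell^3)$. A refutation can be found in time polynomial in the size of the shortest one.
\end{corollary}

\begin{proof}
Every refutation contains the line $L$, since the other axioms have a common zero and the rules are sound. So its size is at least $\Size(L)$. Both $n$ and $\log W$ are $O(\Size(L))$. Now apply Theorems~\ref{thm:lower} and~\ref{thm:upper}. The refutation of Theorem~\ref{thm:upper} can be written down in time polynomial in $\ell$.
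\end{proof}

\section{Connection between $\RL$, $\EPCS$ and $\EPC$}\label{sec:connection}
In \emph{derivations} the square root rule cannot be simulated efficiently: deriving $\BVP$ from its square takes exponential size in $\EPC$ (see \cite{Ale26} and the discussion in \cite{AH}). We show that refutations behave differently. The idea is to read the refutation backwards while maintaining a Nullstellensatz certificate. The identity used for square roots is a standard device in constructive proofs of the Nullstellensatz (see, e.g., \cite{CLR01}).

\begin{theorem}\label{thm:sqrt}
An $\EPCS$ refutation of any set $\Gamma$ can be transformed in polynomial time into an $\EPC$ refutation of $\Gamma$.
\end{theorem}

\begin{proof}
Let $R_1,\dots,R_t=M$ be a $\PCS$ refutation of $\Gamma'$. Keep its extension variables, and add new ones $z_1,\dots,z_t$ with axioms $Z_l=z_l-R_l$. For each $l$, derive by Lemma~\ref{lem:comb} the polynomial
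$$\Lambda_l=\begin{cases}
z_l=Z_l+R_l&\text{if } R_l\in\Gamma',\\
z_l-\alpha z_i-\beta z_j=Z_l-\alpha Z_i-\beta Z_j&\text{if } R_l=\alpha R_i+\beta R_j,\\
z_l-\xi z_j=Z_l-\xi Z_j&\text{if } R_l=\xi R_j,\\
z_l^2-z_j=(z_l+R_l)Z_l-Z_j&\text{if } R_l^2=R_j .
\end{cases}$$
For $l=t,\dots,0$ we now introduce extension variables $g_{l,1},\dots,g_{l,l}$ and derive
$$E_l=1-\sum_{e=1}^l g_{l,e}z_e .$$
Since $E_0=1$, this will be a refutation.

\textit{Base case:} define $g_{t,t}=1/M$ and $g_{t,e}=0$ for $e<t$. Then
$$E_t=-\tfrac1M Z_t-z_t\left(g_{t,t}-\tfrac1M\right)-\sum_{e<t}z_eg_{t,e}$$
is a combination of extension axioms.

\textit{Induction step:} suppose that $E_l$ is derived, where $l\ge1$, and write $g=g_{l,l}$. If $R_l$ is given by one of the first three cases, derive $E_l+g\Lambda_l$. The term $gz_l$ cancels. If $R_l^2=R_j$, derive
$$(1+gz_l)E_l+g^2\Lambda_l=1-\sum_{e<l}(1+gz_l)\,g_{l,e}\,z_e-g^2z_j .$$
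In every case the result has the form $1-\sum_{e<l}q_ez_e$. Each $q_e$ is a polynomial in variables introduced earlier, with at most three terms and of degree at most three. Define $g_{l-1,e}=q_e$ for $e<l$. Subtracting $\sum_{e<l}z_e(g_{l-1,e}-q_e)$ gives $E_{l-1}$.

We have applied Lemma~\ref{lem:comb} $O(t)$ times, always to polynomials whose total size is polynomial in the size of the given refutation. No square roots were used.
\end{proof}

Recall that a line of $\RL$ is a disjunction of linear equations with integer coefficients. The axioms $(x_i=0)\vee(x_i=1)$ are always available. The main rule derives $U\vee U'\vee(\alpha f+\beta f'=0)$ from $U\vee(f=0)$ and $U'\vee(f'=0)$, for $\alpha,\beta\in\Z$. One may also add an equation to a disjunction, merge two identical equations, and delete a false constant equation. The size of a proof is its length with all numbers written in binary. A disjunction $\bigvee_{i=1}^r(f_i=0)$ is translated into the polynomials $y_1\cdots y_r$ and $y_1-f_1,\dots,y_r-f_r$.

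\begin{theorem}[{\cite[Theorem 4.1]{Ale20}}]\label{thm:ale}
If a set of disjunctions has a $\RL$ refutation of size $S$, then its translation, together with the Boolean axioms, has an $\EPCS$ refutation of size polynomial in $S$.
\end{theorem}

The refutation constructed in \cite{Ale20} has polynomially many lines and terms, and polynomial degree. Its size is therefore polynomial in our measure as well. The first part of the next corollary completes the proof of Theorem~\ref{thm:intro-sqrt}.

\begin{corollary}
$\EPC$ p-simulates $\RL$ refutations. For every subset-sum instance, any dag-like $\RL$ refutation of $L=0$ has size $N^{\Omega(1)}$.
\end{corollary}

\begin{proof}
For the first part, combine Theorems~\ref{thm:ale} and~\ref{thm:sqrt}. For the second, the translation of $L=0$ consists of $y_1$ and $y_1-L$, and both are derived from $L$ by one use of the extension rule. So Theorem~\ref{thm:ale} gives a refutation of $\Gamma_L$, and Theorem~\ref{thm:lower} applies.
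\end{proof}

\section*{Open Problems}
\begin{enumerate}
\item Theorem~\ref{thm:main} leaves a polynomial gap. Does every subset-sum instance with $\log W=N^{o(1)}$ need size $N^{1-o(1)}$? Can $\sqrt k$ in Theorem~\ref{thm:intro-primes} be replaced by $k^{1-o(1)}$?
\item Our bound comes entirely from the length of the coefficients. Is there a superpolynomial bound on the number of monomials in refutations of subset-sum instances, at least when all extension variables are affine forms?
\end{enumerate}

\small
\normalsize

\appendix
\section*{Appendix}
In the definition of \cite{Ale20}, a coefficient $p/q$ of a line costs $\lceil\log|p|\rceil+\lceil\log q\rceil$, and nothing else is charged. Let $S_0$ be the size of a refutation in this sense.

\medskip
\noindent\textbf{Claim.} \emph{Every $\EPCS$ refutation of a subset-sum instance $\Gamma_L$ satisfies $S_0+1=\Omega(N^{1/20})$.}
\medskip

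\begin{proofclaim}
We may assume that $N\ge3$. Let $Y$ consist of $0$, $1$, $-1$ and all coefficients of the lines. Every element other than these three costs at least $1$, so $|Y|\le S_0+3$. All numerators and denominators in $Y$ are at most $2^{S_0}$ in absolute value. Let $Y'$ be the set of numbers $c_1c_2-c_3c_4$ with $c_1,\dots,c_4\in Y$. Then $Y\subseteq Y'$ and $|Y'|\le(S_0+3)^4$. The numerators and denominators in $Y'$ are at most $2^{4S_0+1}$ in absolute value. So only $O((S_0+1)^5)$ primes divide a numerator or a denominator of a nonzero element of $Y'$.

Consider a step $R_l=\alpha R_i+\beta R_j$. If $R_i$ and $R_j$ are linearly independent, apply Cramer's rule to the coefficients of two suitable monomials. It shows that $\alpha$ and $\beta$ are quotients of elements of $Y'$. Otherwise we can choose the scalars anew, so that one is $0$ and the other is a quotient of elements of $Y$. This does not change the lines.

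After this choice, the number $D$ of Lemma~\ref{lem:div} has $O((S_0+1)^5)$ distinct prime factors. Take the sets $A$ and $B$ from the proof of Theorem~\ref{thm:lower}. By Lemma~\ref{lem:div} and Theorem~\ref{thm:primes}, $D$ has at least $\sqrt{k/8}-1$ distinct prime factors, where $k\ge\sqrt{N/2}$. The claim follows.
\end{proofclaim}

\end{document}
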